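\documentclass[aos,preprint]{imsart}
\RequirePackage{amsthm,amsmath,amssymb}
\RequirePackage[authoryear]{natbib}
\usepackage[ruled,linesnumbered]{algorithm2e}

\startlocaldefs
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\newtheorem{rem}{Remark}[section]
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\endlocaldefs

\begin{document}

\begin{frontmatter}
\title{Joint Learning of Panel VAR Models with Unknown Shared Structure in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
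\runtitle{Panel VAR Models with Unknown Shared Structure}

\begin{abstract}
Joint estimators for panels of vector autoregressive (VAR) models usually fix in advance how the entities resemble one another, and their guarantees often depend on a good initialization. We show that in large panels neither is necessary. Consider $M$ stable Gaussian VARs of dimension $p$, observed for $T$ periods, with otherwise arbitrary parameters. Let $d_m$ be the Frobenius distance from the parameters of entity $m$ to those of its $M^{1-c}$-th nearest neighbor. If $M\ge p^{C}$ and $T\ge C\log^2M$, a polynomial-time algorithm estimates every entity with squared error $O(d_m^2+\log(M)/T)$. The bound is free of the dimension, and neither term can be removed. Latent groups at distance $\Delta$ are then recovered exactly once $T\gtrsim\log(M)/\Delta^2$, which is optimal. Earlier polynomial-time methods that assume only separation need $T$ to grow as a power of the number of groups. For longer series we also allow unrelated innovation covariances and entity-specific sparse deviations. The same algorithm clusters spherical Gaussian mixtures at the optimal order of separation. The polynomials involved have large degree.
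\end{abstract}

\begin{keyword}
\kwd{clustering}
\kwd{empirical Bayes}
\kwd{joint model}
\kwd{method of moments}
\kwd{panel time series}
\kwd{vector autoregression}
\end{keyword}
\end{frontmatter}

\section{Introduction}\label{sec:intro}

A vector autoregression in $p$ variables has $p^2$ transition coefficients, and one series of length $T$ determines them only up to squared error of order $p^2/T$. Sparsity \citep{basu2015} or a low-rank plus sparse form \citep{basu2019} lowers this cost.

A second resource is available when the same variables are recorded on many entities, such as the subjects of a neuroimaging study: the entities resemble one another. The basic question of joint learning is how much each entity can gain from the others, and whether an efficient algorithm can realize that gain.

Most existing answers prescribe the resemblance. \citet{xu2025} write the transition matrices as $W_m\Phi+S_m$, with a shared low-rank $\Phi$, diagonal weights $W_m$ and sparse $S_m$. Their error bound concerns a nonconvex program initialized near the truth. It requires $T\gtrsim p$ and contains a term $p/T$ however large the panel is. They also find empirically that the fitted weights reveal latent groups, but give no guarantee for this. Another line of work postulates $K$ latent groups \citep{bm2015,chen2022}. If the group parameters are known and lie at distance $\Delta$, series of length about $\log(M)/\Delta^2$ suffice to classify all $M$ entities. The known polynomial-time methods for finding those parameters need series longer by a power of $K$, or additional algebraic conditions. Appendix~\ref{app:lit} reviews this literature.

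In this paper we prescribe no shared structure. We observe $X^m_0,\dots,X^m_T\in\R^p$ from
\begin{equation}\label{eq:model}
X^m_t=A_mX^m_{t-1}+\epsilon^m_t,\qquad \epsilon^m_t\overset{\text{iid}}{\sim}N(0,\Sigma_m),\qquad m=1,\dots,M,
\end{equation}
where the parameters $\theta_m=(A_m,\Sigma_m)$ are fixed and unknown. For points $x=(x_1,\dots,x_M)$ in a Euclidean space, define the \emph{neighborhood radius}
\begin{equation}\label{eq:radius}
d_m(x)=\min\big\{d\ge0:\ \#\{m':\|x_{m'}-x_m\|\le d\}\ge M^{1-c_0}\big\},
\end{equation}
where $c_0>0$ is a small absolute constant. Our main result (Theorem~\ref{thm:short}) is a polynomial-time estimator that satisfies, with high probability,
\begin{equation}\label{eq:main}
\|\widehat A_m-A_m\|_F^2+\|\widehat\Sigma_m-\Sigma_m\|_F^2\le C\Big(d_m(\theta)^2+\frac{\log M}{T}\Big)\qquad\text{for every }m.
\end{equation}
It needs $M$ to be polynomial in $p$, but $T$ only of order $\log^2M$. It takes no initial value, rank or number of groups.

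\begin{example}\label{ex:groups}
Suppose that some entities fall into groups of at least $M^{1-c_0}$ members with common parameters, and that the rest are arbitrary. There may be up to $M^{c_0}$ groups, and they need not be separated. Every grouped entity has $d_m=0$, so it is estimated with squared error $O(\log(M)/T)$. If instead the parameters lie on an unknown bounded Lipschitz surface of fixed dimension, the same rate holds for all but a vanishing fraction of the entities once $M$ exceeds a power of $T$.
\end{example}

The difficulty is that neighbors are hard to recognize. Noise in $D\asymp p^2$ coordinates perturbs an estimated squared distance by $\sqrt D/T$. Tensor powers of logarithmic order can remove the dimension, and \citet{liu2022} showed how to compress such powers one factor at a time. In the present setting their approach meets two obstacles. Distant entities make the high moments too variable to estimate, and without a finite mixture the moments do not have low rank.

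One device removes both. Before estimating each moment matrix, we discard the pairs of entities that already look distant. A test in dimension $ND$ detects squared norms above roughly $\sqrt{ND}$. The surviving moment matrix therefore has trace roughly $\sqrt{ND}$, and it is close to a matrix of rank $N$ as soon as $N\gg D$. The dimension then stops growing from one order to the next. A negative-moment inequality shows that the discarding is strong enough at all distances simultaneously.

Section~\ref{sec:est} describes the algorithm and its guarantees. Section~\ref{sec:cons} derives error bounds for panel VARs, and Section~\ref{sec:opt} gives lower bounds. Section~\ref{sec:gmm} treats Gaussian mixtures, and Section~\ref{sec:concl} concludes. Appendix~\ref{app:var} collects facts on VARs, Appendix~\ref{app:lit} discusses earlier work, and Appendices~\ref{app:alg}--\ref{app:lower} contain the proofs.

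\textbf{Notation.}
We write $\|\cdot\|$ for the Euclidean norm of a vector and the spectral norm of a matrix. The symbols $\|\cdot\|_F$, $\|\cdot\|_\infty$ and $\|\cdot\|_0$ denote the Frobenius norm, the largest absolute entry and the number of nonzero entries. When matrices serve as points, as in \eqref{eq:radius}, they carry the Frobenius norm. The constants $c_0,C_0,C_1,b,\rho$ are absolute. The constants $c,C$ may change from line to line and depend only on $(\kappa,\beta)$ below. Running times count arithmetic operations, eigendecompositions and random draws.

\section{Estimation Procedure}\label{sec:est}

The only restriction on the parameters is uniform stability and conditioning.

\begin{ass}[Stability]\label{ass:stab}
The $M$ series are independent and stationary. There are known constants $\kappa\ge1$ and $\beta\in(0,1)$ such that $\|A_m^h\|\le\kappa\beta^h$ and $\kappa^{-1}I\preceq\Sigma_m\preceq\kappa I$ for all $m$ and all $h\ge0$.
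\end{ass}

The algorithm sees each series only through a few noisy \emph{views}, which Section~\ref{sec:cons} computes from separate time blocks.

\begin{ass}[Views]\label{ass:views}
There are unknown points $\mu_1,\dots,\mu_M\in\R^D$ and a known $\sigma>0$. The vectors $Z_{m,j}$, $m\le M$, $j\le\ell$, are mutually independent, with $\E Z_{m,j}=\mu_m$ and $\Cov(Z_{m,j})\preceq\sigma^2I$. Their laws are unknown and may vary with $m$ and $j$.
\end{ass}

The first stage learns a test for whether two entities are close. We describe it for abstract \emph{units}, which will be differences of two entities. A unit has a hidden \emph{type}, consisting of a vector $\delta\in\R^D$ and the laws of centered vectors $\xi_j$ with covariance at most $I$. Its views are
\begin{equation}\label{eq:unit}
V_j=\delta+\xi_j+G_j,\qquad G_j\sim N(0,I),
\end{equation}
and all $\xi_j$ and $G_j$ are independent given the type. Types are drawn from an arbitrary distribution.

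Let $C_0\ge1$ be the constant of Lemma~\ref{lem:neg}, and put $b=12C_0^4$ and $\rho=40b$. For an accuracy $\eta\in(0,1/4]$, set
\begin{equation}\label{eq:par}
k=\Big\lceil\log_2\frac D\eta\Big\rceil,\qquad N=\Big\lceil\frac{16k^2b^{2k}D}{\eta^2}\Big\rceil,\qquad n=\Big\lceil\frac{64k^3(2b)^{2k}(ND)^2}{\eta^3}\Big\rceil.
\end{equation}
Both $N$ and $n$ are polynomial in $D/\eta$.

\begin{algorithm}[htbp]
\caption{Learning a closeness test}\label{alg:test}
\KwIn{Accuracy $\eta$; independent units with $10k$ views each.}
Set $\Pi_1=I_D$ and $D_1=D$.\\
\For{$i=1,\dots,k$}{
Split the first $10i$ views of a unit into ten runs of length $i$. Let $F_1,\dots,F_{10}\in\R^{D_i}$ be the images under $\Pi_i$ of the tensor products of the runs. The unit \emph{passes level $i$} if $|\langle F_{2j-1},F_{2j}\rangle|\le12^i\sqrt{D_i}$ for $j=1,2,3,4$.\\
Let $\widehat\Omega_i$ be the average of $\one\{\text{passes level }i\}\,(F_9F_{10}'+F_{10}F_9')/2$ over $n$ fresh units.\\
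Let the rows of $U_i$ be the $\min(N,D_i)$ leading orthonormal eigenvectors of $\widehat\Omega_i$. Set $\Pi_{i+1}=(U_i\Pi_i)\otimes I_D$ and $D_{i+1}=\min(N,D_i)D$.
}
\KwOut{The test that accepts a unit if it passes all levels $1,\dots,k$.}
\end{algorithm}

\begin{rem}
The matrix $\Pi_i$ has $D^i$ columns and is never formed. It is applied only to product tensors, through
$\Pi_{i+1}(v_1\otimes\cdots\otimes v_{i+1})=\{U_i\Pi_i(v_1\otimes\cdots\otimes v_i)\}\otimes v_{i+1}$.
Since $D_i\le ND$, Algorithm~\ref{alg:test} runs in time polynomial in $D/\eta$.
\end{rem}

The second stage averages the entities that the test places near a random anchor, and then lets every entity choose among these averages. Set
\begin{equation}\label{eq:par2}
w=M^{-c_0},\quad \eta=\frac{w^5}{10^8b^2D},\quad J=\Big\lceil\frac3w\log\frac1{w\eta}\Big\rceil,\quad n'=\Big\lceil\frac{2000\,bD}{w^3\eta}\Big\rceil.
\end{equation}
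A \emph{draw at scale $R$} picks an entity uniformly at random, divides its first $10k$ views by $2R$, and adds an independent $N(0,I/2)$ vector to each. For $R\ge\sigma$, the differences of two independent draws $m,m'$ have the form \eqref{eq:unit} with $\delta=(\mu_{m'}-\mu_m)/(2R)$.

\begin{algorithm}[htbp]
\caption{Pooling across entities}\label{alg:pool}
\KwIn{Views $Z_{m,j}$ and noise level $\sigma$.}
Start with an empty list $\mathcal L$.\\
\For{$R=\sigma,2\sigma,4\sigma,\dots$, up to the first value that is at least $\sigma\sqrt D$}{
Run Algorithm~\ref{alg:test} on pairs of fresh draws at scale $R$.\\
Make $J$ further draws (\emph{anchors}) and $n'$ further draws (\emph{partners}).\\
For each anchor, average $Z_{m',10k+1}$ over the partners $m'$ whose pair with it is accepted, if there are any. Add the average to $\mathcal L$.
}
\For{$m=1,\dots,M$}{
Take two batches of $\lceil32\log M\rceil$ unused views of $m$. Let $\mathcal L_m$ be $\mathcal L$ together with the coordinatewise median of the first batch.\\
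For each unit vector $u$ parallel to a difference of two points of $\mathcal L_m$, let $y_u$ be the median of $\langle u,Z_{m,j}\rangle$ over the second batch.\\
Let $\widehat\mu_m$ minimize $\max_u|y_u-\langle u,x\rangle|$ over $x\in\mathcal L_m$.
}
\KwOut{$\widehat\mu_1,\dots,\widehat\mu_M$.}
\end{algorithm}

\subsection{Guarantees for Algorithms~\ref{alg:test} and~\ref{alg:pool}}

\begin{thm}\label{thm:pool}
There are absolute constants $c_0\in(0,1/4]$ and $C_1$ with the following property. Suppose that Assumption~\ref{ass:views} holds, $M\ge C_1$, $D\le M^{c_0}$ and $\ell\ge C_1\log M$. Then Algorithm~\ref{alg:pool} runs in time polynomial in $M$, and with probability at least $1-M^{-c_0}$,
\[
\|\widehat\mu_m-\mu_m\|\le C_1\big\{\min\big(d_m(\mu),\sigma\sqrt D\big)+\sigma\big\}\qquad\text{for every }m.
\]
\end{thm}

The proof has three steps. Proposition~\ref{prop:test} shows that the test accepts close pairs, and that the accepted population is narrow in every direction. Proposition~\ref{prop:list} shows that the list has a point near every well-populated ball. A selection argument then completes the proof. All three are given in Appendix~\ref{app:alg}.

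\begin{prop}[Closeness test]\label{prop:test}
Let $a$ be the probability that the output of Algorithm~\ref{alg:test} accepts a new unit, as a function of its type. With probability at least $1-\eta$ over the training units:
\begin{enumerate}
\item[(i)] $a\ge11/15$ whenever $\|\delta\|\le1$;
\item[(ii)] $a\|\delta\|^2\le b\sqrt D$ for every type;
\item[(iii)] $\E\big[a\,\one\{|\langle u,\delta\rangle|>\rho\}\big]\le\eta$ for every unit vector $u$, the expectation being over the type.
\end{enumerate}
\end{prop}

\begin{prop}[Candidate list]\label{prop:list}
Fix $R\ge\sigma$, and suppose that every draw receives its own independent copy of the chosen entity's views. With probability at least $1-3\eta$, every $\mu_m$ with $d_m(\mu)\le R$ lies within $(4\rho+12)R$ of a point added to $\mathcal L$ at scale $R$.
\end{prop}

\section{Consistency of the Parameter Estimates}\label{sec:cons}

Let $Y^m_t$ stack $X^m_t$ on top of $X^m_{t-1}$, and put $\Psi_m=\Cov(Y^m_t)$. The next result turns each series into views.

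\begin{prop}\label{prop:views}
Suppose that Assumption~\ref{ass:stab} holds and $M\ge\max(p^2,C_1)$. Let $\ell=\lceil C_1\log M\rceil$. In each case below one can compute $2\ell$ vectors per entity in polynomial time. Their joint law is within total variation $1/M$ of a law satisfying Assumption~\ref{ass:views} with $\sigma^2=C\log(M)/T$.
\begin{enumerate}
\item[(a)] If $T\ge C\log^2M$, this can be done with $\mu_m=\Psi_m$.
\item[(b)] If $T\ge Cp\log^3(MT)$, this can be done with $\mu_m=\bar A_m$, where $\|\bar A_m-A_m\|_F\le\sigma$.
\end{enumerate}
\end{prop}

Part (a) and Theorem~\ref{thm:pool} give the main result.

\begin{thm}\label{thm:short}
Suppose that Assumption~\ref{ass:stab} holds, $M\ge(2p)^C$ and $T\ge C\log^2M$. There is an estimator, computable in time polynomial in $M$ and $T$, such that with probability at least $1-2M^{-c_0}$, for every $m$,
\[
\|\widehat A_m-A_m\|_F^2+\|\widehat\Sigma_m-\Sigma_m\|_F^2\le C\Big\{\min\Big(d_m(\theta)^2,\frac{p^2\log M}{T}\Big)+\frac{\log M}{T}\Big\}.
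\]
\end{thm}

\begin{rem}
The guarantee is individual. The bound for entity $m$ depends only on its own neighborhood, whatever the rest of the panel looks like. An entity without close neighbors keeps the rate of separate estimation, up to a logarithm.
\end{rem}

\begin{cor}[Latent groups]\label{cor:groups}
In the setting of Theorem~\ref{thm:short}, consider disjoint groups of at least $M^{1-c_0}$ entities each. Suppose that parameters differ by at most $c\Delta$ within a group and by at least $\Delta$ across groups. Entities outside the groups are arbitrary. If also $T\ge C\log(M)/\Delta^2$, then on the event of Theorem~\ref{thm:short} two grouped entities belong to the same group if and only if $\|\widehat\theta_m-\widehat\theta_{m'}\|_F<\Delta/2$.
\end{cor}

\begin{cor}[Arbitrary low-complexity structure]\label{cor:cover}
In the setting of Theorem~\ref{thm:short}, suppose that $M^{c_0/2}$ balls of radius $\varepsilon$ cover $\theta_1,\dots,\theta_M$. Then on the same event all but $M^{1-c_0/2}$ entities have squared error at most $C\{\varepsilon^2+\log(M)/T\}$.
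\end{cor}

In Theorem~\ref{thm:short}, neighbors must have similar innovation covariances. For longer series this is unnecessary, and sparse deviations can also be set aside.

\begin{thm}\label{thm:long}
Suppose that Assumption~\ref{ass:stab} holds, $M\ge(2p)^C$ and $T\ge Cp\log^3(MT)$. Let $A_m=L_m+S_m$, where $\|S_m\|_0\le s$ and $\|L_m\|_\infty\le\alpha$ for a known $\alpha$. There is a polynomial-time estimator such that with probability at least $1-3M^{-c_0}$, for every $m$,
\[
\|\widehat L_m-L_m\|_F^2+\|\widehat S_m-S_m\|_F^2\le C\Big\{d_m(L)^2+s\alpha^2+\frac{(s+1)\log M}{T}\Big\}.
\]
\end{thm}

\begin{cor}[Unrestricted weights]\label{cor:rows}
In the setting of Theorem~\ref{thm:long}, let $L_m=W_m\Phi$ with arbitrary diagonal $W_m$ and arbitrary $\Phi$. If Algorithm~\ref{alg:pool} is applied to each row separately, then with probability at least $1-3M^{-c_0/2}$,
\[
\frac1M\sum_{m=1}^M\big(\|\widehat L_m-L_m\|_F^2+\|\widehat S_m-S_m\|_F^2\big)\le C\Big\{(s+1)\alpha^2+\frac{(p+s)\log M}{T}\Big\}.
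\]
\end{cor}

\begin{rem}
The normalization of \citet{xu2025} corresponds to $\alpha^2\asymp1/p$. With $\Phi$ of rank $r$, their Theorem~3.1 has the order $(r+s)/p+(s\log p+p)/T+rp/(MT)$. Take $M$ to be a sufficiently large power of $p$. Corollary~\ref{cor:rows} then attains this order for $L_m$ and $S_m$, up to a logarithm, with no initialization and no rank condition. If the weights form large groups, Theorem~\ref{thm:long} gives $s/p+(s+1)\log(p)/T$, so the term $p/T$ disappears. Our results retain their term $s/p$, and they do not cover the small panels that their theory allows.
\end{rem}

\section{Optimality of the Rates}\label{sec:opt}

Neither term of \eqref{eq:main} can be removed, even with unlimited computation.

\begin{thm}\label{thm:lower}
Let $p\ge2$, $\kappa\beta\ge1$ and $M\ge C$. The following panels satisfy Assumption~\ref{ass:stab} with $\Sigma_m=I$.
\begin{enumerate}
\item[(a)] Let $0<\Delta^2\le\min\{1,c\log(M)/T\}$. There is a family of panels, each made of two homogeneous groups at distance $\Delta$ and with $d_m(\theta)=0$ for all $m$, with the following property. Every clustering procedure errs with probability at least $1/2$ on some member. Every estimator has $\max_m\|\widehat A_m-A_m\|_F\ge\Delta/2$ with probability at least $1/2$ on some member.
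\item[(b)] Let $d^2\le\min\{1,p^2/T\}$. For every estimator there is a panel with $\max_md_m(\theta)\le d$ on which $M^{-1}\sum_m\E\|\widehat A_m-A_m\|_F^2\ge cd^2$.
\end{enumerate}
\end{thm}

Thus, for $\Delta^2\le1/\log M$, the length required by Corollary~\ref{cor:groups} is optimal up to a constant. For constant $\Delta$ we require $\log^2M$ periods against a lower bound of $\log M$. The extra logarithm pays for the gaps between time blocks.

\section{Application to Gaussian Mixtures}\label{sec:gmm}

A single Gaussian observation can be split into independent views, so Theorem~\ref{thm:pool} also applies to the normal means problem.

\begin{cor}\label{cor:gmm}
Let $X_m\sim N(\mu_m,I_D)$, $m\le M$, be independent with arbitrary means, where $M\ge C_1$ and $D\le M^{c_0}$. There is a polynomial-time estimator such that, with probability at least $1-M^{-c_0}$,
\[
\|\widehat\mu_m-\mu_m\|^2\le C\{d_m(\mu)^2+\log M\}\qquad\text{for every }m.
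\]
\end{cor}

In particular, take a mixture of $K$ standard spherical Gaussians whose dimension and inverse weights are polynomial in $K$. A sample whose size is a large enough power of $K$ is clustered exactly, in polynomial time, once the means are $C\sqrt{\log K}$ apart. No bound on the largest distance between means is needed. Below this order of separation, polynomially many observations do not suffice to learn the means \citep{regev2017}. The best polynomial-time result we know for general means requires separation $(\log K)^{1/2+\gamma}$ for a fixed $\gamma>0$ \citep{liu2022}.

\section{Conclusion}\label{sec:concl}

In a polynomially large panel, an entity can be estimated to within the radius of its neighborhood plus $\sqrt{\log(M)/T}$, up to a constant. This holds whatever structure produces the neighborhood, and it is achieved in polynomial time.

The results are theoretical. The exponent $c_0$ that our proof yields is very small, the algorithm is not practical as stated, and we report no experiments. Three questions remain open: the best value of $c_0$, the need for $T\gtrsim\log^2M$, and whether unrelated innovation covariances can be allowed when $T\ll p$.

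\begin{appendix}

\section{Properties of the VAR Model}\label{app:var}

We drop the index $m$ and write $\Gamma=\Cov(X_t)$. Let $\widehat\Psi$ be the average of $Y_tY_t'$ over $\nu$ consecutive times.

\begin{lem}\label{lem:var}
Under Assumption~\ref{ass:stab} the following hold.
\begin{enumerate}
\item[(i)] The eigenvalues of $\Gamma$ and $\Psi$ lie in an interval $[c,C]$. For two admissible parameters, $\|\Psi-\widetilde\Psi\|_F\le C\|\theta-\widetilde\theta\|_F$.
\item[(ii)] $\Var\langle H,\widehat\Psi\rangle\le C\|H\|_F^2/\nu$ for every matrix $H$. If $\nu\ge p$, then $\E\|\widehat\Psi-\Psi\|^2\le Cp/\nu$.
\item[(iii)] Take $q$ blocks of consecutive observations, each starting at least $g\ge1$ periods after the previous one ends. The Kullback--Leibler divergence of their joint law from the product of their marginals is at most $Cqp\beta^{2g}$.
\end{enumerate}
\end{lem}

\begin{proof}
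(i) We have $\Gamma=\sum_{h\ge0}A^h\Sigma(A')^h$, which gives the bounds for $\Gamma$. The vector $Y_t$ is the image of the independent pair $(\epsilon_t,X_{t-1})$ under $\left(\begin{smallmatrix}I&A\\0&I\end{smallmatrix}\right)$. This matrix and its inverse are bounded, which gives the bounds for $\Psi$. The blocks of $\Psi$ are $\Gamma$, $A\Gamma$ and its transpose. The Lipschitz bound therefore follows from
\[
\Gamma-\widetilde\Gamma=\sum_{h\ge0}A^h\big\{\Sigma-\widetilde\Sigma+(A-\widetilde A)\widetilde\Gamma A'+\widetilde A\widetilde\Gamma(A-\widetilde A)'\big\}(A')^h.
\]

(ii) The autocovariances $A^h\Gamma$ have summable norms. Hence the Gaussian vector $y$ that stacks the $\nu$ values of $Y_t$ has covariance of norm at most $C$, and $\Var(y'By)\le C\|B\|_F^2$ for every $B$. Taking $B=I_\nu\otimes H/\nu$ proves the first claim. For a unit vector $v$, the Hanson--Wright inequality gives $\Pp(|v'(\widehat\Psi-\Psi)v|>x)\le2e^{-c\nu\min(x,x^2)}$, as in \citet{basu2015}. Take a union bound over a $1/4$-net of size $9^{2p}$ and integrate the tail.

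(iii) By the chain rule and the Markov property, the divergence is a sum of at most $q$ mutual informations $I(X_0;X_h)$ with $h\ge g$. Put $\Gamma_h=\Cov(X_h\mid X_0)\succeq\Sigma$. Then
\[
2I(X_0;X_h)=\log\det\big(I+\Gamma_h^{-1}A^h\Gamma(A')^h\big)\le\kappa\tr\big(A^h\Gamma(A')^h\big)\le Cp\beta^{2g}.\qedhere
\]
\end{proof}

\section{Literature Overview and Comparisons}\label{app:lit}

\emph{Prescribed structure.} Besides \citet{xu2025}, joint estimators have been built on a shared basis of transition matrices \citep{modi2024} and on shared linear representations \citep{zhang2023,cai2026}. When the prescribed structure is correct, these methods need far fewer entities than ours.

\emph{Latent groups.} \citet{bm2015} estimate groups by a least squares criterion of $K$-means type, and \citet{blm2022} use groups to approximate continuous heterogeneity. Neither gives a polynomial-time guarantee. \citet{chen2022} cluster linear dynamical systems through their autocovariances, and their clustering stage needs trajectories whose length grows as a power of $K$. \citet{bakshi2023} use short trajectories, but assume observed random inputs and a joint nondegeneracy condition. For independent regression data, \citet{kong2020a} need some tasks with about $\sqrt K$ observations. \citet{kong2020b} reduce this to about $\log K$ at quasi-polynomial cost.

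\emph{Gaussian mixtures and empirical Bayes.} Spectral clustering needs separation of order $K^{1/4}$ \citep{vempala2004}. Separation $\sqrt{\log K}$ was reached in quasi-polynomial time by \citet{dks2018}, \citet{hopkins2018} and \citet{kss2018}. \citet{liu2022} obtained polynomial time at $(\log K)^{1/2+\gamma}$. \citet{dk2024} reached $\sqrt{\log K}$ under a restriction on the spread of the means. These polynomial-time results concern finite mixtures with a common noise law. Nonparametric maximum likelihood adapts to a general population \citep{saha2020,song2026}, but it is not known to be computable in polynomial time when the dimension grows.

\emph{Sources of the ingredients.} Recursive compression of tensor powers, its use on differences of pairs, and the averaging of accepted partners are due to \citet{liu2022}. Products of independent batch averages appear in \citet{kong2020a,kong2020b}. The selection step combines the ideas of \citet{yatracos1985} and \citet{lugosi2019}, and the use of separated blocks follows \citet{yu1994}. Lemma~\ref{lem:neg} is an elementary multilinear relative of the inequality of \citet{carbery2001}. The new elements are the filter inside every compression step and the resulting trace bound \eqref{eq:key}. They are what permit arbitrary populations, unbounded distances and unknown noise laws.

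\section{Proofs of the Guarantees for the Algorithms}\label{app:alg}

Fix the type of a unit and put $Q=\delta\delta'+I$, so that $\E V_jV_j'\preceq2Q$.

\begin{lem}[Negative moments]\label{lem:neg}
There is an absolute constant $C_0\ge1$ such that, for every $i\ge1$ and every matrix $\Lambda$ with $D^i$ columns,
\[
\E\,\|\Lambda(V_1\otimes\cdots\otimes V_i)\|^{-1/2}\le C_0^{\,i}\,\big\{\tr(\Lambda Q^{\otimes i}\Lambda')\big\}^{-1/4}.
\]
\end{lem}

\begin{proof}
For a standard normal $G$ and real $y$, we have $\E|y+G|^{-1/2}\le C'(1+|y|)^{-1/2}$ with an absolute constant $C'\ge1$. Let $v$ be a unit vector, $y=\langle v,\delta\rangle$ and $\zeta=\langle v,\xi_1\rangle$. Then $\E|\zeta|\le1$ and $1+|y|\le(1+|y+\zeta|)(1+|\zeta|)$. Hence
\[
\E|\langle v,V_1\rangle|^{-1/2}\le C'(1+|y|)^{-1/2}\,\E(1+|\zeta|)^{1/2}\le C_0\,(v'Qv)^{-1/4},
\]
with $C_0=\sqrt2C'$. By homogeneity, the outer inequality holds for all $v\ne0$.

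Let $i=1$. Let $v_j'$ be the nonzero rows of $\Lambda$, and put $\tau=\tr(\Lambda Q\Lambda')$. Then $\|\Lambda V_1\|^2/\tau$ is a convex combination of the ratios $\langle v_j,V_1\rangle^2/(v_j'Qv_j)$, with weights $v_j'Qv_j/\tau$. Convexity of $x\mapsto x^{-1/4}$ gives the claim.

For $i>1$, condition on $V_2,\dots,V_i$ and apply the case $i=1$. The trace that results equals $\|\Lambda^\sharp(V_2\otimes\cdots\otimes V_i)\|^2$, where $\Lambda^\sharp z$ stacks the vectors $\Lambda(Q^{1/2}e_j\otimes z)$, $j\le D$. Since $\tr(\Lambda^\sharp Q^{\otimes(i-1)}\Lambda^{\sharp\prime})=\tr(\Lambda Q^{\otimes i}\Lambda')$, induction completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:test}]
Each $\Pi_i$ has orthonormal rows. Define
\[
f_i(x)=\Pi_ix^{\otimes i},\qquad B_i=\Pi_iQ^{\otimes i}\Pi_i',
\]
and let $a_i$ be the probability that a unit of the given type passes level $i$. Then $a\le a_i$ for every $i$. Given the type and $\Pi_i$, the vectors $F_1,\dots,F_{10}$ of level $i$ are independent, with
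\[
\E F_j=f_i(\delta),\qquad \E F_jF_j'\preceq2^iB_i,\qquad B_i\succeq f_i(\delta)f_i(\delta)'.
\]

\emph{Step 1: close pairs pass.} If $\|\delta\|\le1$, then $\E V_jV_j'\preceq3I$ and so $\E F_jF_j'\preceq3^iI$. Therefore $\E\langle F_1,F_2\rangle^2\le9^iD_i$. By Markov's inequality, each of the four comparisons at level $i$ fails with probability at most $16^{-i}$. The total is at most $4\sum_{i\ge1}16^{-i}=4/15$, which proves (i).

\emph{Step 2: large features are suppressed.} The number $\langle F_1,F_2\rangle$ is a linear function $\Lambda$ of $V_1\otimes\cdots\otimes V_{2i}$, and $\Lambda Q^{\otimes2i}\Lambda'=\|B_i\|_F^2$. Lemma~\ref{lem:neg} and Markov's inequality give
\[
\Pp\big(|\langle F_1,F_2\rangle|\le12^i\sqrt{D_i}\big)\le C_0^{2i}\big(12^i\sqrt{D_i}/\|B_i\|_F\big)^{1/2}.
\]
The four comparisons are independent, so $a_i\|B_i\|_F^2\le b^{2i}D_i$. Since $a_i\le\sqrt{a_i}$ and $\|f_i(\delta)\|^2\le\|B_i\|_F$, it follows that
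\begin{equation}\label{eq:key}
a_i\,\|f_i(\delta)\|^2\le b^i\sqrt{D_i}\qquad\text{for every type.}
\end{equation}
The case $i=1$ proves (ii).

\emph{Step 3: compression loses little.} Condition on the earlier levels. Passing level $i$ is independent of $(F_9,F_{10})$ given the type. So $\widehat\Omega_i$ has mean
\[
\Omega_i=\E\big[a_if_i(\delta)f_i(\delta)'\big]\succeq0,
\]
and \eqref{eq:key} gives $\tr\Omega_i\le b^k\sqrt{ND}$. By Step 2,
\[
a_i\,\E\|F_9\|^2\,\E\|F_{10}\|^2\le a_i4^i(\tr B_i)^2\le4^iD_i\,a_i\|B_i\|_F^2\le(2b)^{2k}(ND)^2.
\]
Hence $\E\|\widehat\Omega_i-\Omega_i\|_F^2\le\eta^3/(64k^3)$, by the choice of $n$. With probability at least $1-\eta$ we therefore have $\|\widehat\Omega_i-\Omega_i\|\le\eta/(8k)$ at all $k$ levels. We work on this event.

Put $P_i=I-U_i'U_i$. If $D_i\le N$, then $P_i=0$. Otherwise the $(N+1)$-st eigenvalue of $\Omega_i$ is at most $\tr(\Omega_i)/N$, and Weyl's inequality gives
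\begin{equation}\label{eq:lost}
\|P_i\Omega_iP_i\|\le\frac{\tr\Omega_i}{N}+2\|\widehat\Omega_i-\Omega_i\|\le b^k\sqrt{\frac DN}+\frac{\eta}{4k}\le\frac{\eta}{2k}.
\end{equation}

\emph{Step 4: distant pairs are rejected.} Fix any unit vector $u$, and define
\[
h_i=\langle f_i(\delta),f_i(u)\rangle,\qquad r_i=\langle f_i(\delta),P_if_i(u)\rangle.
\]
Then $h_1=\langle u,\delta\rangle$. Since $f_{i+1}(x)=U_if_i(x)\otimes x$, we have $h_{i+1}=(h_i-r_i)h_1$. Also $\|f_i(u)\|\le1$, so \eqref{eq:lost} gives $\E[a_ir_i^2]\le\eta/(2k)$. Therefore
\begin{equation}\label{eq:exc}
\E\big[a\,\one\{\max_{i<k}|r_i|>1\}\big]\le\eta/2.
\end{equation}

Now consider a type with $|h_1|>\rho$ and $\max_{i<k}|r_i|\le1$. By induction, $|h_{i+1}|\ge(|h_i|-1)\rho\ge|h_i|\rho/2$. Hence $\|f_k(\delta)\|\ge|h_k|\ge(20b)^k$. Since $D/\eta\le2^k$, \eqref{eq:par} gives $\sqrt{ND}\le5k(2b)^k$. By \eqref{eq:key},
\[
a\le a_k\le\frac{b^k\cdot5k(2b)^k}{(20b)^{2k}}=\frac{5k}{200^k}\le2^{-k-1}\le\frac\eta2.
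\]
Together with \eqref{eq:exc}, this proves (iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:list}]
Rescale so that $R=1/2$. Then $\sigma\le1/2$ and $\delta=\mu_{m'}-\mu_m$. Condition on a test for which Proposition~\ref{prop:test} holds.

Among the points $\mu_m$ with $d_m(\mu)\le R$, choose a maximal set whose pairwise distances exceed $2R$, and call its elements \emph{centers}. The balls of radius $R$ about the centers are disjoint, and each holds at least $wM$ entities. So there are at most $1/w$ centers. By maximality, it suffices to find a list point within $2\rho+5=(4\rho+10)R$ of each center.

Fix a center $x$ and let $\mathcal B=\{m:\|\mu_m-x\|\le1/2\}$. Let $\chi$ indicate that the pair formed by an anchor and a partner $m'$ is accepted.

\emph{Step 1: a set of partners that is narrow in every direction.} Put $\vartheta=\sqrt{\eta/w}$. Let $\mathcal H$ be the set of entities $m'$ that are accepted with probability more than $\vartheta$ when the anchor is a random draw from $\mathcal B$. If $m\in\mathcal B$ and $|\langle u,\mu_{m'}-x\rangle|>\rho+1$, then $|\langle u,\delta\rangle|>\rho$. So Proposition~\ref{prop:test}(iii) gives, for every unit vector $u$,
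\begin{equation}\label{eq:narrow}
\Pp\big(m'\in\mathcal H,\ |\langle u,\mu_{m'}-x\rangle|>\rho+1\big)\le\frac{\eta}{w\vartheta}=\vartheta.
\end{equation}
The set $\mathcal H$ does not depend on the realized anchor, so $u$ may depend on it.

\emph{Step 2: good anchors.} Write $\Pp'$ and $\E'$ for probability and expectation over the partner, given the anchor and its views. Call an anchor from $\mathcal B$ \emph{good} if
\[
q:=\Pp'(\chi=1)\ge\frac w4,\qquad \Pp'(\chi=1,\,m'\notin\mathcal H)\le8\vartheta,\qquad \E'\big[\chi\|\mu_{m'}-x\|^2\big]\le24b\sqrt D.
\]
We bound the three failure probabilities by Markov's inequality.
\begin{itemize}
\item By Proposition~\ref{prop:test}(i), a pair from $\mathcal B$ is rejected with probability at most $4/15$. So the first condition fails with probability at most $(4/15)/(3/4)=16/45$.
\item The second quantity has mean at most $\vartheta$, by the definition of $\mathcal H$. So the second condition fails with probability at most $1/8$.
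\item We have $\|\mu_{m'}-x\|^2\le2\|\delta\|^2+1/2$. By Proposition~\ref{prop:test}(ii), the third quantity has mean at most $3b\sqrt D$. So the third condition fails with probability at most $1/8$.
\end{itemize}
A random anchor is therefore good with probability at least $w/3$. None of the $J$ anchors is good with probability at most $w\eta$.

\emph{Step 3: a good anchor locates the center.} Let $v=\E'[\chi(\mu_{m'}-x)]$, and let $u$ be any unit vector. By \eqref{eq:narrow} and the second condition, the event $\{\chi=1,\ |\langle u,\mu_{m'}-x\rangle|>\rho+1\}$ has $\Pp'$-probability at most $9\vartheta$. The Cauchy--Schwarz inequality and the choice of $\eta$ in \eqref{eq:par2} give
\[
\langle u,v\rangle\le(\rho+1)q+\big(216\,\vartheta b\sqrt D\big)^{1/2}\le(\rho+1)q+\frac w4.
\]
Hence $\|v\|\le(\rho+2)q$.

Let $\widehat q$ and $\widehat v$ be the averages of $\chi$ and of $\chi(Z_{m',10k+1}-x)$ over the $n'$ partners. The test does not use view $10k+1$, so these averages have means $q$ and $v$. Their mean squared errors are at most $1/n'$ and $(24b\sqrt D+D)/n'$. By the choice of $n'$, both errors are at most $w/8\le q/2$, except with probability $w\eta$. In that case the list point $x+\widehat v/\widehat q$ lies within $2\rho+5$ of $x$.

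Apply Step 3 to the first good anchor of each center. A union bound over the centers and over the failure of the test gives the probability $1-3\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pool}]
There are at most $D+1$ scales, and $D/\eta\le10^8b^2M^{7c_0}$. The total number of draws is at most an absolute power of $D/\eta$. Choose $c_0$ so small that, for $M\ge C_1$, this number is at most $M^{1/3}$ and $k\le\log_2M$. Then $C_1\log M$ views per entity suffice, and the running time is polynomial in $M$.

Some entity is drawn twice with probability at most $M^{-1/3}$. Outside this event the draws can be coupled with those of Proposition~\ref{prop:list}. So its conclusion holds at all scales, except with probability $M^{-1/3}+3\eta(D+1)$.

The two final batches are independent of each other and of $\mathcal L$. In any fixed direction, a view lies within $2\sigma$ of its mean with probability at least $3/4$. By Hoeffding's inequality, a median over a batch does so with probability at least $1-M^{-4}$. The algorithm computes at most $2M^3$ medians, so all are this accurate except with probability $2/M$. For $M\ge C_1$, the failure probabilities sum to at most $M^{-c_0}$.

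Let $x^*$ be the point of $\mathcal L_m$ nearest to $\mu_m$, and let $r^*$ be its distance. The coordinatewise median gives $r^*\le2\sigma\sqrt D$. If $d_m(\mu)\le\sigma\sqrt D$, some scale satisfies $d_m(\mu)\le R\le2\max\{d_m(\mu),\sigma\}$, and then $r^*\le(4\rho+12)R$. The selection criterion at $x^*$ is at most $r^*+2\sigma$, and so is the criterion at $\widehat\mu_m$. Taking $u$ parallel to $\widehat\mu_m-x^*$ gives $\|\widehat\mu_m-x^*\|\le2r^*+4\sigma$. Thus $\|\widehat\mu_m-\mu_m\|\le3r^*+4\sigma$, which proves the theorem.
\end{proof}

\section{Proofs of the Consistency Results}\label{app:cons}

\begin{proof}[Proof of Proposition~\ref{prop:views}]
(a) Cut each series into $2\ell$ blocks of $\nu=\lfloor T/(4\ell)\rfloor$ transitions, separated by gaps of $\lceil C\log M\rceil$ periods. They fit because $T\ge C\log^2M$. By Lemma~\ref{lem:var}(iii) and Pinsker's inequality, all blocks of the panel may be treated as independent at a total variation cost of $1/M$. Take the matrix $\widehat\Psi$ of each block as a view, and apply Lemma~\ref{lem:var}(ii).

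(b) Choose constants $\gamma>0$ and $\lambda\in(0,1)$ with $\|I-\gamma\Gamma\|\le\lambda$ for every admissible $\Gamma$. Put $\nu=\lfloor(1-\lambda)T/(4\ell)\rfloor$ and $q=\lceil C\log(pT)\rceil$. Each view uses $q$ blocks, the $i$-th having $\nu_i=\lceil Cp\rceil+\lceil\lambda^{q-i}\nu\rceil$ transitions. All blocks are separated by $\lceil C\log(MT)\rceil$ periods. They fit because $T\ge Cp\log^3(MT)$, and as in (a) they may be treated as independent.

The view is the last iterate $\check A_q$ of gradient descent on successive blocks:
\[
\check A_0=0,\qquad \check A_i=\check A_{i-1}+\frac{\gamma}{\nu_i}\sum_{t\in\text{block }i}(X_t-\check A_{i-1}X_{t-1})X_{t-1}'.
\]
Let $\widehat\Psi_i$ be computed from block $i$. Then
\[
\check A_i-A=(\check A_{i-1}-A)(I-\gamma\Gamma)+\gamma E_i,\qquad E_i=[\,I,\,-\check A_{i-1}\,](\widehat\Psi_i-\Psi)[\,0,\,I\,]',
\]
and the $E_i$ are martingale differences. Thus $\bar A=\E\check A_q$ satisfies $\|\bar A-A\|_F\le\kappa\sqrt p\,\lambda^q\le\sigma$.

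Put $x_i=(\E\|\check A_i-A\|^2)^{1/2}$. Lemma~\ref{lem:var}(ii) gives $x_i\le\lambda x_{i-1}+C\sqrt{p/\nu_i}\,(1+x_{i-1})$. So $x_i\le C$ for all $i$, provided that the constant in $\nu_i$ is large enough. The variance bound in the same lemma now gives
\[
\Var\langle H,\check A_q\rangle=\gamma^2\sum_{i=1}^q\E\langle H(I-\gamma\Gamma)^{q-i},E_i\rangle^2\le C\|H\|_F^2\sum_{i=1}^q\frac{\lambda^{2(q-i)}}{\nu_i}\le\frac{C\|H\|_F^2}{\nu}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
Apply Theorem~\ref{thm:pool} with $D=4p^2$ to the views of Proposition~\ref{prop:views}(a). By Lemma~\ref{lem:var}(i), $d_m(\Psi)\le Cd_m(\theta)$. Symmetrize each output and clip its eigenvalues to the interval of that lemma. This is the Frobenius projection onto a convex set containing $\Psi_m$, so it does not increase the error.

In terms of the $p\times p$ blocks of $\Psi$, we have $A=\Psi_{12}\Psi_{22}^{-1}$ and $\Sigma=\Psi_{11}-\Psi_{12}\Psi_{22}^{-1}\Psi_{21}$. Define the estimates by the same formulas. On the convex set all factors are bounded in spectral norm, so both maps are Lipschitz in Frobenius norm with constant $C$.
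\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:groups} and~\ref{cor:cover}]
A grouped entity has $d_m(\theta)\le c\Delta$. For suitable constants with $c<1/4$, its error is at most $\Delta/8$, and the triangle inequality gives Corollary~\ref{cor:groups}. For Corollary~\ref{cor:cover}, the balls holding fewer than $M^{1-c_0}$ entities together hold at most $M^{1-c_0/2}$. Every other entity has $d_m(\theta)\le2\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Use the views of Proposition~\ref{prop:views}(b). Let $\widetilde A_m$ be the entrywise median of the first $\ell$ of them. As in the proof of Theorem~\ref{thm:pool}, with probability at least $1-1/M$ we have $\|\widetilde A_m-A_m\|_\infty\le3\sigma$ for all $m$.

Let $\widehat S_m$ keep the entries of $\widetilde A_m$ that exceed $\alpha+3\sigma$ in absolute value. Then $\widehat S_m-S_m$ vanishes outside the support of $S_m$, and its entries are at most $2\alpha+6\sigma$ in absolute value. Condition on the first $\ell$ views, and subtract $\widehat S_m$ from the others. The resulting views have means $\mu_m=\bar A_m-\widehat S_m$, and
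\begin{equation}\label{eq:resid}
\|\mu_m-L_m\|_F\le\varepsilon:=\sigma+\sqrt s\,(2\alpha+6\sigma).
\end{equation}
Hence $d_m(\mu)\le d_m(L)+2\varepsilon$. Apply Theorem~\ref{thm:pool} and set $\widehat L_m=\widehat\mu_m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rows}]
Keep the notation of the last proof, and apply Theorem~\ref{thm:pool} to each of the $p\le M^{c_0/2}$ rows. Fix a row $j$. Let $\varepsilon_{mj}$ be the norm of row $j$ of $\mu_m-L_m$, and let $d_{mj}$ be the radius \eqref{eq:radius} for the $j$-th rows of $\mu_1,\dots,\mu_M$.

The $j$-th rows of the $L_m$ lie on a segment of length at most $2\alpha\sqrt p$. Order the entities along it, and cut them into runs of between $2h$ and $4h$ members, where $h=\lceil M^{1-c_0}\rceil$. In each run, at least $h$ members have $\varepsilon_{mj}^2$ at most twice its average $\bar\varepsilon^{\,2}$ over the run. So $d_{mj}$ is at most the length of the run's interval plus $\varepsilon_{mj}+\sqrt2\,\bar\varepsilon$. The squared lengths sum to at most $4\alpha^2p$. Summing over $m$ and $j$ and using \eqref{eq:resid},
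\[
\frac1M\sum_{m,j}d_{mj}^2\le C\big(p^2\alpha^2M^{-c_0}+\varepsilon^2\big)\le C(\alpha^2+\varepsilon^2).
\]
Theorem~\ref{thm:pool} adds $Cp\sigma^2$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gmm}]
Let $\ell=\lceil C_1\log M\rceil$. For each $m$, draw independent standard Gaussian vectors $G_1,\dots,G_\ell$ with average $\bar G$, and set $Z_{m,j}=X_m+\sqrt\ell\,(G_j-\bar G)$. These vectors are jointly Gaussian and uncorrelated, each with law $N(\mu_m,\ell I)$. Apply Theorem~\ref{thm:pool} with $\sigma^2=\ell$.
\end{proof}

\section{Proof of the Lower Bounds}\label{app:lower}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $q=\lfloor p/2\rfloor$ and write $X_t=(y_t,x_t)$ with $y_t\in\R^q$. We use models in which $x_t$ is standard Gaussian noise and $y_t=\Theta x_{t-1}+e_t$, with $e_t$ standard Gaussian and $\|\Theta\|_F\le1$. Here $A^2=0$ and $\|A\|\le1\le\kappa\beta$, so Assumption~\ref{ass:stab} holds. The observed path is a function of $T+2$ independent pairs $(x_{t-1},y_t)$. The Kullback--Leibler divergence between two such models is therefore at most $(T+2)\|\Theta-\widetilde\Theta\|_F^2/2$. We use Fano's inequality and Assouad's lemma \citep[Chapter~2]{tsybakov2009}.

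(a) Fix $\Theta_1$ with $\|\Theta_1\|_F=\Delta$. In a reference panel, the first $\lceil M/2\rceil$ entities have $\Theta=\Theta_1$ and the rest have $\Theta=0$. Form $\lfloor M/2\rfloor$ panels by switching one entity from $0$ to $\Theta_1$. For large $M$ both groups have at least $M^{1-c_0}$ members, so every $d_m(\theta)$ is zero. Each panel has divergence at most $(T+2)\Delta^2/2$ from the reference. By Fano's inequality, every rule misidentifies the switched entity, on some panel, with probability at least
\[
1-\frac{(T+2)\Delta^2/2+\log2}{\log\lfloor M/2\rfloor}\ge\frac12.
\]
A correct partition would identify that entity, and so would estimates whose errors are all below $\Delta/2$.

(b) For each entity, fill a $q\times q$ block of $\Theta$ with entries $\pm d/(2q)$. Any two parameters then differ by at most $d$. Changing one sign gives divergence at most $(T+2)d^2/(2q^2)$, which is bounded by an absolute constant. Assouad's lemma, applied to the $Mq^2$ signs, gives total risk at least $cMq^2(d/q)^2=cMd^2$.
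\end{proof}

\end{appendix}

\end{document}
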